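\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\BB}{\mathbb B}
\newcommand{\FF}{\mathbb F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\cH}{\mathcal H}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\rk}{rank}

\title[The degree of a ball map]{D'Angelo's degree bound for ball maps\\ and its range of validity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 32H35; Secondary 47A48, 47A56}
\keywords{ball map, degree conjecture, Hankel matrix, noncommutative analytic function}

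\begin{document}

\begin{abstract}
In this paper we estimate the degree $d$ of a rational proper map from the unit ball of $\CC^n$ to the unit ball of $\CC^N$, for $n\ge3$. D'Angelo conjectured that $d\le (N-1)/(n-1)$. For general rational maps this was known for $N$ up to about $4n$. We prove it for all $N\le(2^{n-3}/n)^n$. This range is optimal up to the constant in the base, since the inequality fails for some $N\le(2^{n+5}/n)^n$. Within the range, the maps attaining equality are transfer functions of unitary matrices, and so come from noncommutative analytic maps on the row ball. For arbitrary $N$ we replace the known quadratic estimate by $d\le N^{n/(n-1)}$.

The main tool is a sharp dimension inequality for families of subspaces which preserve orthogonality.
\end{abstract}
\maketitle

\section{Introduction}
Given a positive integer $n$, let $\BB_n$ denote the open unit ball of $\CC^n$. A {\bf ball map} is a rational proper holomorphic map $f:\BB_n\to\BB_N$.

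Helton, Klep and McCullough \cite{HKM} showed that the noncommutative (NC) analogs of ball maps are, up to normalization, direct sums of a fixed linear pencil and a contraction-valued map. They contrasted this with the abundance of classical ball maps for $N\gg n$ \cite[Chapter 5]{DA1}. The basic quantitative question about that abundance is how large the degree can be. The main result of this paper gives the exact answer for $N$ up to $2^{n^2-O(n\log n)}$.

The rest of this introduction fixes the terminology, states the results, and describes the method.

\subsection{The Degree Conjecture}
Write a ball map as $f=p/q$, where $q$ and the entries of $p=(p_1,\dots,p_N)$ are polynomials with no common factor. The largest of their degrees is the {\bf degree} $d$ of $f$. Inner products are linear in the first variable. Since $\|p\|=|q|$ on the unit sphere, there is a polynomial $A$ in $(z,\bar w)$ such that
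\begin{equation}\label{eq:polar}
 \ip{p(z)}{p(w)}-q(z)\overline{q(w)}=(\ip zw-1)\,A(z,w).
\end{equation}

For $N\ge n$, let $D(n,N)$ be the largest degree of a ball map $\BB_n\to\BB_N$. (There are no ball maps for $N<n$.) D'Angelo's {\bf degree conjecture} \cite{DKR,DA2} asserts that $d\le 2N-3$ for $n=2$, and that
\begin{equation}\label{eq:conj}
 d\le\frac{N-1}{n-1}\qquad\text{for } n\ge3.
\end{equation}
Equality in \eqref{eq:conj} holds for the Whitney maps, given by $W_1(z)=z$ and $W_{d+1}(z)=(z_1,\dots,z_{n-1},z_nW_d(z))$.

\subsection{The Main Result}

\begin{theorem}\label{thm:main}
Suppose $n\ge7$ and
\begin{equation}\label{eq:range}
 n\le N\le\frac12\Big(\frac{2^{n-1}}{n-1}-n\Big)^{n-1}.
\end{equation}
Then every ball map $\BB_n\to\BB_N$ satisfies \eqref{eq:conj}. Thus
$D(n,N)=\lfloor (N-1)/(n-1)\rfloor$.
\end{theorem}

The upper limit in \eqref{eq:range} exceeds $10^{14}$ for $n=10$ and $10^{84}$ for $n=20$. For $3\le n\le6$ see Remark \ref{rem:small}.

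We can also identify the extremal maps. Regard $f$ as a row, and let $L$ be the homogeneous linear pencil
$L(z)=\begin{pmatrix}z_1I_d&\cdots&z_nI_d\end{pmatrix}$.

\begin{theorem}\label{thm:extremal}
Let $n$ and $N$ be as in Theorem {\rm\ref{thm:main}}. A ball map $f:\BB_n\to\BB_N$ of degree $d$ gives equality in \eqref{eq:conj} if and only if there is a unitary
$U=(U_{ij})_{i,j=1}^2:\CC^d\oplus\CC^N\to\CC^{nd}\oplus\CC$ such that
\begin{equation}\label{eq:transfer}
 f(z)=U_{22}+U_{21}\big(I-L(z)U_{11}\big)^{-1}L(z)U_{12}.
\end{equation}
\end{theorem}

Formula \eqref{eq:transfer} can be evaluated at tuples of matrices. Hence every extremal map is the first level of a contraction-valued NC analytic function on the pencil ball $\mathcal B_L$ of \cite{HKM}, which here is the row ball.

The method gives an estimate in every codimension.

\begin{theorem}\label{thm:general}
For all $N\ge n\ge3$,
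\[
 D(n,N)\le\frac{N-1}{n-1}+\frac{N^{n/(n-1)}}{2^{n-2}}.
\]
\end{theorem}

The following examples show that a restriction of the size \eqref{eq:range} is necessary.

\begin{theorem}\label{thm:example}
If $n\ge3$, $k\ge1$ and $N=4n\binom{2k+n}{n}$, then
$D(n,N)\ge\dfrac{k+1}{n\,2^n}\,N$.
\end{theorem}

\begin{corollary}\label{cor:threshold}
Let $n\ge 3$, and let $N_*(n)$ be the least $N$ for which some ball map $\BB_n\to\BB_N$ violates \eqref{eq:conj}. Then
\[
 \frac18\cdot\frac{2^n}{n}<N_*(n)^{1/n}\le32\cdot\frac{2^n}{n}.
\]
Moreover, there is a $c_n>0$ such that $c_nN^{1+1/n}\le D(n,N)\le N^{1+1/(n-1)}$ for all $N\ge n$.
\end{corollary}

We do not determine the exact exponent of growth for fixed $n$, and we obtain no new upper bound for $n=2$.

\subsection{Related work}
The book \cite{DA2} surveys the degree problem. The results closest to ours are the following.
\begin{enumerate}[\rm (a)]
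\item Forstneri\v c \cite{Fo} proved that, for $n\ge2$, sufficiently smooth proper maps between balls are rational, with degree bounded in terms of $n$ and $N$. Meylan \cite{Me} obtained $D(2,N)\le N(N-1)/2$. D'Angelo and Lebl \cite{DL1} deduced $D(n,N)\le N(N-1)/(2(2n-3))$, which to our knowledge was the best general bound.

\item For monomial maps the conjecture is a theorem of D'Angelo, Kos and Riehl \cite{DKR} for $n=2$, and of Lebl and Peters \cite{LP} for $n\ge3$. The latter paper also describes the extremal monomial maps for $n\ge4$.

\item For arbitrary rational maps, the conjecture is known for $N\le2n-1$ \cite{Fa,HJ}, for maps of geometric rank one with $n\ge3$ \cite{HJX}, for $N\le4n-6$ with $n\ge7$ \cite{JY}, and for $(n,N)=(2,4)$ \cite{HSY}. The Huang--Ji--Yin gap conjecture, recently settled in \cite{WYZ}, concerns target dimensions $N=O(n^{3/2})$.

\item Several of our tools have precedents. Gao and Ng \cite{GN} study ball maps as maps preserving orthogonality, and initial monomials are used for related rank estimates in \cite{GLV}. Lemma \ref{lem:hankel} combines Kronecker's theorem on Hankel matrices with the differentiation argument behind the Grauert--M\"ulich theorem \cite{OSS}. The limits in Section \ref{sec:orth} are modeled on collisions of fat points in polynomial interpolation \cite{Ev}. The last step in the proof of Theorem \ref{thm:extremal} is the standard realization argument for multipliers of the Drury--Arveson space \cite{BTV}; ball maps arising from such multipliers are discussed in \cite{DJM}. Section \ref{sec:large} uses D'Angelo's tensor operation \cite{DA1} and the feedback connection of circuit theory.
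\end{enumerate}

\subsection{Orthogonal Families and Their Derivatives}
Let $X$ and $E$ be finite dimensional Hilbert spaces, and let $\CC(X)$ be the field of rational functions on $X$. A {\bf family} over $X$ is a $\CC(X)$-linear subspace $\cP$ of $\CC(X)\otimes E$. Its dimension over $\CC(X)$ is its {\bf rank}, and the polynomial maps $X\to E$ belonging to $\cP$ are its {\bf sections}. One may think of $\cP$ as a subspace of $E$ depending rationally on $v\in X$.

\begin{theorem}\label{thm:rank}
Let $m=\dim X\ge2$, and let $\cP_1\supseteq\cP_2\supseteq\cdots$ be families over $X$ such that
\begin{enumerate}[\rm (1)]
\item $\sigma(v)\perp\tau(w)$ whenever $\sigma,\tau$ are sections of $\cP_1$ and $v\perp w$;
\item the partial derivatives of each section of $\cP_{j+1}$ belong to $\cP_j$.
\end{enumerate}
Then
\[
 \dim E\ge\sum_{j\ge1}\binom{m}{2j-1}\rk\cP_j .
\]
\end{theorem}

The first term, $m\rk\cP_1$, is what one gets by evaluating $\cP_1$ on an orthonormal basis. The point is that the coefficients add up to $2^{m-1}$. Earlier rank bounds in this spirit, for a single vector-valued polynomial, are Huang's lemma \cite{Hu} and its higher order version \cite{DL2}.

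To a ball map of degree $d$ we attach families as in Theorem \ref{thm:rank}, with $m=n-1$ and $\dim E=N-1$, whose ranks add up to $d$. We then show that these ranks decrease at a definite rate.

\subsection{Readers Guide}
Section \ref{sec:prelim} contains two elementary lemmas. Theorem \ref{thm:rank} is proved in Section \ref{sec:orth}. The families attached to a ball map are constructed in Section \ref{sec:hankel}. Theorems \ref{thm:main}, \ref{thm:extremal} and \ref{thm:general} are proved in Section \ref{sec:main}. Section \ref{sec:large} proves Theorem \ref{thm:example} and Corollary \ref{cor:threshold}.

\section{Preliminaries}\label{sec:prelim}
In this section and the next, $m=\dim X\ge2$.

\begin{lemma}\label{lem:dense}
Let $k\le m$. A nonzero holomorphic polynomial on $X^k$ is nonzero on a dense open subset of the set of orthonormal $k$-tuples.
\end{lemma}

\begin{proof}
We may assume $k=m$ and regard the polynomial $h$ as a function on $\CC^{m\times m}$. If $h$ vanished on the unitary group, then $h\circ\exp$ would vanish on the skew-Hermitian matrices. These are a real form of $\CC^{m\times m}$, so $h$ would be zero. Density follows because the unitary group is a connected real analytic manifold.
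\end{proof}

The polynomial $\ip vw$ in the variables $(v,\bar w)$ is irreducible. For families $\cQ,\cR$ and an integer $e\ge0$, write $\cQ\perp_e\cR$ if $\ip{\sigma(v)}{\tau(w)}$ is divisible by $\ip vw^e$ for all sections $\sigma$ of $\cQ$ and $\tau$ of $\cR$. It is enough to check this on spanning sets of sections, since $\ip vw$ divides no nonzero product $a(v)\overline{b(w)}$. Condition (1) of Theorem \ref{thm:rank} says $\cP_1\perp_1\cP_1$.

\begin{lemma}\label{lem:order}
Under the hypotheses of Theorem {\rm\ref{thm:rank}}, $\cP_i\perp_{i+j-1}\cP_j$ for all $i,j\ge1$.
\end{lemma}

\begin{proof}
Otherwise there are sections $\sigma$ of $\cP_i$ and $\tau$ of $\cP_j$ with $\ip{\sigma(v)}{\tau(w)}=\ip vw^hB$, where $h\le i+j-2$ and $\ip vw$ does not divide $B$. Write $h=a+b$ with $0\le a<i$ and $0\le b<j$. Applying $\partial_{v_1}^a\partial_{\bar w_1}^b$ in orthonormal coordinates gives
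\[
 \ip{\partial_1^a\sigma(v)}{\partial_1^b\tau(w)}\equiv h!\,\bar w_1^{\,a}v_1^{\,b}B \pmod{\ip vw}.
\]
The left side is divisible by $\ip vw$, because both derivatives are sections of $\cP_1$. The right side is not.
\end{proof}

\section{Collisions of Orthogonal Families}\label{sec:orth}
We prove Theorem \ref{thm:rank} by induction on $m$. The inductive step lets two subspaces at nearby points collide. This adds their ranks, at the cost of restricting to a hyperplane.

Let $\cQ,\cQ'$ be families over $X$. A polynomial map $y:X\times X\times\CC\to E$ is a {\bf collision} of $(\cQ,\cQ')$ if, for some $M\ge0$,
\begin{equation}\label{eq:collision}
 t^My(v,\nu,t)=\sigma_2(v,\nu,t)-\sigma_1(v,\nu,t).
\end{equation}
Here $\sigma_1$ is a combination of vectors $\sigma(v)$ with $\sigma$ a section of $\cQ$, and $\sigma_2$ is a combination of vectors $\sigma'(v+t\nu)$ with $\sigma'$ a section of $\cQ'$. The coefficients in both combinations are polynomials in $(v,\nu,t)$.

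\begin{lemma}\label{lem:many}
Suppose $\cQ\perp_1\cQ'$, and let $r=\rk\cQ+\rk\cQ'$. Then $r\le\dim E$, and there are collisions $y_1,\dots,y_r$ of $(\cQ,\cQ')$ such that the vectors $y_i(v,\nu,0)$ are linearly independent over $\FF=\CC(v,\nu)$.
\end{lemma}

\begin{proof}
Choose bases of $\cQ$ and $\cQ'$ consisting of sections. By Lemma \ref{lem:dense} there is an orthonormal pair $(v,w)$ such that the first basis is independent at $v$ and the second at $w$. These two sets of vectors are orthogonal, so together they are independent. In particular $r\le\dim E$.

It follows that the first basis at $v$ and the second at $v+t\nu$ span an $r$-dimensional subspace $S$ of $\FF(t)\otimes E$. The $\FF[t]$-module $S\cap(\FF[t]\otimes E)$ is a direct summand of $\FF[t]\otimes E$, since the quotient is torsion free. So it has a basis $y_1,\dots,y_r$ which remains independent at $t=0$. The coefficients expressing $y_i$ in terms of the spanning vectors have a common denominator $t^M\delta$, where $\delta$ is a polynomial with $\delta(v,\nu,0)\neq0$. We may choose $\delta$ so that $\delta y_i$ is a polynomial map. Now replace $y_i$ by $\delta y_i$.
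\end{proof}

The next lemma is the heart of the argument.

\begin{lemma}\label{lem:key}
Let $m\ge3$ and $e\ge0$. Suppose that
\[
 \cQ\perp_e\cR,\qquad \cQ'\perp_e\cR,\qquad \cQ\perp_e\cR',\qquad \cQ'\perp_{e+1}\cR'.
\]
Let $y$ and $\tilde y$ be collisions of $(\cQ,\cQ')$ and $(\cR,\cR')$ respectively, and fix a unit vector $\nu\in X$. Then
$\ip{y(v,\nu,0)}{\tilde y(w,\nu,0)}$, as a function of $v,w\in\nu^\perp$, is divisible by $\ip vw^e$.
\end{lemma}

\begin{proof}
Write $t^My=\sigma_2-\sigma_1$ and $t^{M'}\tilde y=\tau_2-\tau_1$ as in \eqref{eq:collision}. Fix nonzero orthogonal vectors $v,w\in\nu^\perp$, and put $\hat v=v/\|v\|^2$ and $\hat w=w/\|w\|^2$. Let $x,a,b,t,s$ be complex variables. Evaluate
\[
 y,\sigma_1,\sigma_2\ \text{ at }\ (v+x\hat w,\ \nu+a\hat w,\ t),\qquad
 \tilde y,\tau_1,\tau_2\ \text{ at }\ (w,\ \nu+\bar b\hat v,\ \bar s).
\]
Then
\[
 R_{ij}=\ip{\sigma_i}{\tau_j},\qquad P=\ip y{\tau_1},\qquad Q=\ip{\sigma_1}{\tilde y},\qquad Y=\ip y{\tilde y}
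\]
are polynomials in $x,a,b,t,s$. Since $\ip{v+x\hat w}{w}=x$ and $\dim\nu^\perp\ge2$, it suffices to show, for each such $v,w$ and each $0\le h<e$, that the coefficient $c$ of the monomial $x^h$ in $Y$ is zero.

We have
\begin{equation}\label{eq:four}
\begin{gathered}
 R_{21}=R_{11}+t^MP,\qquad R_{12}=R_{11}+s^{M'}Q,\\
 R_{22}=R_{11}+t^MP+s^{M'}Q+t^Ms^{M'}Y.
\end{gathered}
\end{equation}
The sections making up $\sigma_i$ and $\tau_j$ are evaluated at two points whose inner product is $\lambda_{ij}$, where
\[
 \lambda_{11}=x,\quad \lambda_{21}=x+ta,\quad\lambda_{12}=x+sb,\quad\lambda_{22}=x+ta+sb+ts.
\]
By hypothesis $\lambda_{ij}^e$ divides $R_{ij}$, and $\lambda_{22}^{e+1}$ divides $R_{22}$.

Assign the bidegree $(1,1)$ to $x$, the bidegree $(1,0)$ to $t$ and $b$, and the bidegree $(0,1)$ to $s$ and $a$. Each $\lambda_{ij}$ is bihomogeneous. In \eqref{eq:four}, take the components of bidegree $(M+h,M'+h)$, apply $\partial_x^h/h!$, and then set $t=s=1$.

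Under this operation $R_{ij}$ becomes a polynomial $S_{ij}(x,a,b)$ divisible by $\lambda_{ij}|_{t=s=1}$, and $S_{22}$ is divisible by $(x+a+b+1)^2$. The relevant component of $P$ has first degree $h$, so its $h$-th derivative in $x$ involves neither $x$ nor $b$. Thus $t^MP$ becomes a polynomial $\alpha(a)$. In the same way $s^{M'}Q$ becomes a polynomial $\beta(b)$, and $t^Ms^{M'}Y$ becomes $c$. Hence
\[
 S_{21}=S_{11}+\alpha(a),\qquad S_{12}=S_{11}+\beta(b),\qquad S_{22}=S_{11}+\alpha(a)+\beta(b)+c.
\]
Setting $x=a=0$ in the first identity gives $\alpha(0)=0$. Setting $x=b=0$ in the second gives $\beta(0)=0$. Setting $x=0$ in the third shows that $(a+b+1)^2$ divides $\alpha(a)+\beta(b)+c$. Differentiate in $a$ and put $b=-1-a$ to get $\alpha'=0$. Likewise $\beta'=0$. So $\alpha=\beta=0$, and therefore $c=0$.
\end{proof}

\begin{proposition}\label{prop:binomial}
Let $\cQ_0,\dots,\cQ_{m-1}$ be families over $X$ such that $\cQ_i\perp_{\lceil(i+j)/2\rceil}\cQ_j$ for all $i,j$. Then
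\[
 \dim E\ge\sum_{i=0}^{m-1}\binom{m-1}{i}\rk\cQ_i .
\]
\end{proposition}

\begin{proof}
Note that $\cQ_i\perp_1\cQ_{i+1}$. For $m=2$ the claim is the first assertion of Lemma \ref{lem:many}.

Let $m\ge3$. For each $i\le m-2$ take the collisions of $(\cQ_i,\cQ_{i+1})$ given by Lemma \ref{lem:many}. By Lemma \ref{lem:dense} there is an orthonormal pair $(v_0,\nu)$ such that, for each $i$, their values at $(v_0,\nu,0)$ are independent. The corresponding maps $v\mapsto y(v,\nu,0)$ therefore span a family $\tilde\cQ_i$ over $\nu^\perp$ of rank $\rk\cQ_i+\rk\cQ_{i+1}$. Lemma \ref{lem:key}, with $e=\lceil(i+j)/2\rceil$, gives $\tilde\cQ_i\perp_e\tilde\cQ_j$. By induction,
\[
 \dim E\ge\sum_{i=0}^{m-2}\binom{m-2}{i}(\rk\cQ_i+\rk\cQ_{i+1}),
\]
and Pascal's rule completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:rank}}]
Put $\cQ_{2j-2}=\cQ_{2j-1}=\cP_j$. By Lemma \ref{lem:order}, Proposition \ref{prop:binomial} applies. The coefficient of $\rk\cP_j$ is $\binom{m-1}{2j-2}+\binom{m-1}{2j-1}=\binom m{2j-1}$.
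\end{proof}

\begin{remark}\rm
Theorem \ref{thm:rank} is sharp. Take $E=\operatorname{Sym}^{2k+1}X$, and let $\cP_j$ be the family $v^{k+j}\operatorname{Sym}^{k+1-j}X$ for $j\le k+1$, and zero otherwise. Equality holds because each monomial is uniquely a squarefree monomial times a square.
\end{remark}

\section{The Hankel Filtration of a Ball Map}\label{sec:hankel}
In this section and the next, $f=p/q:\BB_n\to\BB_N$ is a ball map of degree $d$, with $n\ge3$, and $m=n-1$.

Let $\FF=\CC(z,v)$, where $z,v\in\CC^n$, and expand
\[
 G(\lambda)=f(z+v/\lambda)-f(z)=\sum_{l\ge1}g_l\lambda^{-l},\qquad
 g_l(z,v)=\frac1{l!}\Big(\sum_kv_k\partial_{z_k}\Big)^lf(z).
\]
For $c=\sum_lc_l\lambda^l\in\FF[\lambda]$ and $i\ge1$, the coefficient of $\lambda^{-i}$ in $cG$ is
\[
 H_i(c)=\sum_lc_l\,g_{l+i}\in\FF^N .
\]
Thus $H_i$ is the $i$-th block row of the Hankel matrix of $G$. Define
\[
 \cN_j=\bigcap_{1\le i<j}\ker H_i,\qquad \cP_j=H_j(\cN_j),\qquad r_j=\dim_\FF\cP_j .
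\]
In particular $\cN_1=\FF[\lambda]$, and $\cP_1$ is spanned by the $g_l$.

\begin{lemma}\label{lem:hankel}
We have $\sum_jr_j=d$. Moreover, $\cP_{j+1}\subseteq\cP_j$ and $\partial_{v_k}\cP_{j+1}\subseteq\cP_j$ for all $j$ and $k$.
\end{lemma}

\begin{proof}
Let $\hat q=\lambda^dq(z+v/\lambda)$ and $\hat p=\lambda^dp(z+v/\lambda)$. Then $\hat q$ has degree $d$ in $\lambda$. The degree $d$ homogenizations of $q,p_1,\dots,p_N$ have no common factor, so a general projective line misses their common zeros. Hence $\hat q$ and the entries of $\hat p$ have no common factor in $\FF[\lambda]$. Consequently $cG$ is a polynomial if and only if $\hat q$ divides $c$. So $\bigcap_j\cN_j$ has codimension $d$ in $\FF[\lambda]$. Since $\cP_j\cong\cN_j/\cN_{j+1}$, the first claim follows.

Let $c\in\cN_{j+1}$. Since $H_i(\lambda c)=H_{i+1}(c)$, we have $\lambda c\in\cN_j$ and $H_{j+1}(c)\in\cP_j$. Next put $c'=\lambda\,\partial_{v_k}c-\partial_{z_k}c$. The identity $\partial_{v_k}g_{l+1}=\partial_{z_k}g_l$ gives
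\[
 H_i(c')=\partial_{v_k}\big(H_{i+1}(c)\big)-\partial_{z_k}\big(H_i(c)\big).
\]
Hence $c'\in\cN_j$ and $\partial_{v_k}(H_{j+1}(c))=H_j(c')\in\cP_j$.
\end{proof}

We now specialize $z$ to a point of the sphere. Choose a basis of polynomial maps for each $\cP_j$. Express the basis of $\cP_1$ in terms of the $g_l$. Express the basis of $\cP_{j+1}$, and its first derivatives in $v$, in terms of the basis of $\cP_j$. Let $\Delta(z,v)$ be the product of $q(z)$, a common denominator of the coefficients in these expressions, and a nonzero maximal minor of each basis.

Call a unit vector $\zeta$ {\bf regular} if $\Delta(\zeta,v_0)\ne0$ for some $v_0\in\zeta^\perp$. By Lemma \ref{lem:dense}, regular vectors are dense in the sphere. For regular $\zeta$, setting $z=\zeta$ in the bases gives families over $\CC^n$, and by restriction families over $\zeta^\perp$. In both cases the ranks are still $r_j$, the inclusions of Lemma \ref{lem:hankel} still hold, and the first family is spanned by the $g_l(\zeta,\cdot)$. We continue to denote these families by $\cP_j$.

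\begin{proposition}\label{prop:dimension}
$\displaystyle N-1\ge\sum_{j\ge1}\binom m{2j-1}r_j$.
\end{proposition}

\begin{proof}
Let $\zeta$ be regular, and let $v,w\in\zeta^\perp$ be orthogonal. By \eqref{eq:polar},
$\ip{f(\zeta+tv)}{f(\zeta+sw)}=1$ for all small $t$ and $s$. Comparing coefficients shows that $g_l(\zeta,v)$ is orthogonal to $f(\zeta)$ and to every $g_{l'}(\zeta,w)$. So Theorem \ref{thm:rank} applies with $X=\zeta^\perp$ and $E=f(\zeta)^\perp$.
\end{proof}

\begin{proposition}\label{prop:decay}
For every $J\ge1$,
\[
 \sum_{j>J}r_j\le r_J^{1+1/m}.
\]
Also, if $r_{j+i}\neq0$, then $r_j\ge\binom{i+m}m$.
\end{proposition}

\begin{proof}
After a unitary change of variables, $\zeta=(0,\dots,0,1)$ is regular. Here we use the families $\cP_j$ over $\CC^n$. Define a linear map
\[
 \phi:\CC^N\to\CC[x_1,\dots,x_m],\qquad \phi(y)=\ip y{p(\bar x_1,\dots,\bar x_m,1)},
\]
and extend it linearly over $\CC(v)$. On $\CC^N$, the kernel of $\phi$ is the orthogonal complement of the span of $p(\zeta+\zeta^\perp)$. For $v_0\in\zeta^\perp$ this span contains every $g_l(\zeta,v_0)$. Choosing $v_0$ with $\Delta(\zeta,v_0)\ne0$, we see that $\phi$ is injective on $\cP_1$.

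Let $\ell=v_1x_1+\dots+v_mx_m+v_n$. For $w=(\bar x,1)$ we have $\ip{\zeta+tv}w=1+t\ell$. So where $\ell=0$, equation \eqref{eq:polar} shows that $\ip{f(\zeta+tv)}{p(w)}$ does not depend on $t$. Hence $\ell$ divides every element of $\phi(\cP_1)$.

Write each nonzero element of $\CC(v)[x]$ as a polynomial in $x_1,\dots,x_{m-1},\ell$. Its {\bf initial exponent} is the least exponent in $\mathbb Z^m$ which occurs, where exponents are compared first by the power of $\ell$ and then lexicographically. Let $B_j$ be the set of initial exponents of elements of $\phi(\cP_j)$. By Gaussian elimination, $|B_j|=r_j$.

Let $0\ne y\in\cP_{j+1}$, and write $\phi(y)=\ell^h\psi$, where $h\ge1$ and $\ell$ does not divide $\psi$. Then
\[
 \phi(\partial_{v_k}y)=h\,\ell^{h-1}(\partial_{v_k}\ell)\,\psi+\ell^h\partial_{v_k}\psi .
\]
Let $\gamma$ be the initial exponent of $\phi(y)$, and let $\epsilon_1,\dots,\epsilon_m$ be the standard basis of $\mathbb Z^m$. The displayed element has initial exponent $\gamma-\epsilon_m+\epsilon_k$ if $k<m$, and $\gamma-\epsilon_m$ if $k=n$. Since $y$ and its derivatives lie in $\cP_j$,
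\begin{equation}\label{eq:sumset}
 B_j+\epsilon_m\supseteq B_{j+1}+\{0,\epsilon_1,\dots,\epsilon_m\}.
\end{equation}
Iterating \eqref{eq:sumset} proves the second assertion.

Let $\pi_k$ denote deletion of the $k$-th coordinate. The Loomis--Whitney inequality \cite{LW} states that $|B|^{m-1}\le\prod_k|\pi_kB|$ for finite $B\subseteq\mathbb Z^m$. Hence for some $k$,
\[
 |B\cup(B+\epsilon_k)|\ge|B|+|\pi_kB|\ge|B|+|B|^{1-1/m}.
\]
By \eqref{eq:sumset}, $r_j-r_{j+1}\ge r_{j+1}^{1-1/m}$. Therefore $r_{j+1}\le r_J^{1/m}(r_j-r_{j+1})$ for $j\ge J$. Summing over $j$ gives the first assertion.
\end{proof}

\section{The Main Results}\label{sec:main}

\subsection{Degree Bounds}
Let $J=\lceil m/2\rceil$. Then $\sum_{j\le J}\binom m{2j-1}=2^{m-1}$, and $\binom m{2j-1}\ge m$ for $j<J$. Since the $r_j$ are nonincreasing, Proposition \ref{prop:dimension} gives
\begin{equation}\label{eq:rJ}
 r_J\le (N-1)/2^{m-1}.
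\end{equation}
By Lemma \ref{lem:hankel} and Proposition \ref{prop:decay}, $d\le\sum_{j\le J}r_j+r_J^{1+1/m}$. Subtracting $m$ times this from the inequality of Proposition \ref{prop:dimension} yields
\begin{equation}\label{eq:master}
\begin{split}
 N-1-md\ \ge\ &\sum_{j<J}\Big[\binom m{2j-1}-m\Big](r_j-r_J)\\
 &+m\,r_J\Big(\frac{2^{m-1}}m-J-r_J^{1/m}\Big).
\end{split}
\end{equation}
Every term of the sum in the first line is nonnegative.

\begin{proof}[Proof of Theorem {\rm\ref{thm:main}}]
For $n\ge7$ the number $2^{m-1}/m-n/2$ is positive, and \eqref{eq:range} reads $N\le2^{m-1}(2^{m-1}/m-n/2)^m$. Since $J\le n/2$, inequality \eqref{eq:rJ} gives
\begin{equation}\label{eq:strict}
 r_J^{1/m}<2^{m-1}/m-J.
\end{equation}
So the right side of \eqref{eq:master} is nonnegative, which proves \eqref{eq:conj}. The Whitney maps, padded with zero entries, give the value of $D(n,N)$.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:general}}]
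If $m\ne3$, then $2^{m-1}\ge mJ$. So \eqref{eq:master} gives $d\le(N-1)/m+r_J^{1+1/m}$, and \eqref{eq:rJ} gives $r_J^{1+1/m}\le N^{1+1/m}/2^{m-1}$. If $m=3$, use instead $d\le r_1+r_1^{4/3}$, together with $r_1\le(N-1)/3$ and $3^{4/3}>4$.
\end{proof}

\begin{remark}\label{rem:small}\rm
Let $T=\lfloor2^{m-1}/m\rfloor$. Then $\sum_{j\le i}\binom m{2j-1}\ge mi$ for all $i\le T$. If $r_{T+1}=0$, summation by parts in Proposition \ref{prop:dimension} therefore gives \eqref{eq:conj}. If $r_{T+1}\ne0$, then Propositions \ref{prop:dimension} and \ref{prop:decay} give
\[
 N>\sum_{j\le T+1}\binom m{2j-1}\binom{T+1-j+m}m .
\]
Thus for $n=3,4,5,6$, inequality \eqref{eq:conj} holds when $N\le6,\,13,\,80,\,496$ respectively.
\end{remark}

\subsection{Extremal Maps}

\begin{proof}[Proof of Theorem {\rm\ref{thm:extremal}}]
If $U$ exists, then $d+N=nd+1$, which is equality in \eqref{eq:conj}.

Conversely, suppose $N-1=md$. By \eqref{eq:master} and \eqref{eq:strict}, $r_J=0$. Since $J\ge3$ and $\binom m3>m$, also $r_2=r_J=0$. Hence $r_1=d$. Put
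\[
 K(z,w)=\frac{A(z,w)}{q(z)\overline{q(w)}}=\frac{1-\ip{f(z)}{f(w)}}{1-\ip zw}.
\]
We show that $K$ is a positive kernel of rank $d$. Say that $A$ has rank at most $d$ on a set if all matrices $(A(z_i,z_j))$, with the $z_i$ in that set, do.

\smallskip\noindent{\it Step 1: $A$ has rank at most $d$ on $\zeta+\{\zeta,e\}^\perp$ for every orthonormal pair $(\zeta,e)$.}
By continuity it suffices to treat a dense set of pairs. Let $\zeta$ be regular, $X=\zeta^\perp$ and $E=f(\zeta)^\perp$. For $v\in X$ let $P(v)\subseteq E$ be the span of the $g_l(\zeta,v)$.

The elements of $\cP_1$ whose derivatives along $X$ lie in $\cP_1$ form a family $\cP'$ over $X$. Theorem \ref{thm:rank}, applied to $\cP_1\supseteq\cP'\supseteq0$, gives $md\ge md+\binom m3\rk\cP'$. So $\cP'=0$. That is, the $\CC(X)$-linear map $\sigma\mapsto(\partial_k\sigma\bmod\cP_1)_k$ is injective on $\cP_1$. It is then injective pointwise off a proper algebraic subset of $X$. By Lemma \ref{lem:dense}, we may assume that $e$ lies off this subset, and that $e$ belongs to an orthonormal basis $e_1=e,e_2,\dots,e_m$ of $X$ with all $\Delta(\zeta,e_i)\ne0$. A dense set of orthonormal bases $e_2,\dots,e_m$ of $X'=X\cap e^\perp$ then has the latter property. For each of them, counting dimensions gives $E=\bigoplus_iP(e_i)$.

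For $a\in P(e)$ choose a section $\sigma$ of $\cP_1$ with $\sigma(e)=a$, depending linearly on $a$. For $v\in X$ let $\beta_va$ be the component of $\partial_v\sigma(e)$ orthogonal to $P(e)$. As $P(te)=P(e)$ for $t\neq0$, we have $\beta_e=0$. So no nonzero $a$ is annihilated by all $\beta_v$ with $v\in X'$.

For a basis as above, $\sigma(e+te_2)\perp P(e_i)$ for $i\ge3$. Hence $\beta_{e_2}a\in P(e_2)$, and likewise $\beta_{e_3}a\in P(e_3)$. By continuity, the sesquilinear form $(v,w)\mapsto\ip{\beta_va}{\beta_wa'}$ on $X'$ vanishes on orthogonal pairs. Therefore
\[
 \ip{\beta_va}{\beta_wa'}=\ip vw\,\kappa(a,a')
\]
for a form $\kappa$ on $P(e)$, which is positive definite by the previous paragraph. It follows that $\beta_v$ maps $P(e)$ onto $P(v)$ for a dense set of $v\in X'$. For small such $v$, write $f(\zeta+v)-f(\zeta)=\beta_va(v)$. By \eqref{eq:polar},
\begin{equation}\label{eq:gram}
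 \ip{f(\zeta+v)-f(\zeta)}{f(\zeta+w)-f(\zeta)}=\ip vw\,K(\zeta+v,\zeta+w)
\end{equation}
for all small $v,w\in X$. So $K(\zeta+v,\zeta+w)=\kappa(a(v),a(w))$ whenever the right side is defined and $\ip vw\ne0$. Since $\dim P(e)=d$ and $A$ is a polynomial, Step 1 follows.

\smallskip\noindent{\it Step 2: $A$ has rank at most $d$ on every complex affine $2$-plane.}
Write the plane as $z_0+\Pi$ with $z_0\perp\Pi$. By real analyticity we may assume $\|z_0\|>1$. Choose a unit vector $\zeta\perp\Pi$ with $\ip{z_0}\zeta=1$, and a unit vector $e$ orthogonal to $\Pi$, $z_0$ and $\zeta$. The plane lies in $\zeta+\{\zeta,e\}^\perp$, so Step 1 applies.

\smallskip\noindent{\it Step 3: the realization.}
Take an orthonormal pair $(\zeta,e)$ with $\Delta(\zeta,e)\ne0$. By \eqref{eq:gram} there are points $w_1,\dots,w_d$ on the line $\zeta+\CC e$ such that $\Gamma=(K(w_i,w_j))$ is positive definite. Any $z$ lies in a plane containing this line. By Step 2, the Schur complement of $\Gamma$ in the matrix of $K$ at $w_1,\dots,w_d,z$ vanishes. That is, $K(z,z)=h(z)h(z)^*$ for the row $h(z)=(K(z,w_j))_j\,\Gamma^{-1/2}$. Polarizing gives
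\[
 h(z)L(z)L(w)^*h(w)^*+1=h(z)h(w)^*+f(z)f(w)^* .
\]
The rows $(hL,\,1)$ and $(h,\,f)$ have the same length $nd+1$. So there is a unitary $U$ with $(hL,\,1)U=(h,\,f)$. Eliminating $h$ gives \eqref{eq:transfer}.
\end{proof}

\section{Larger Codimension}\label{sec:large}
In this section we prove Theorem \ref{thm:example}. We first build a matrix function which is isometric on the sphere and has few rows but many poles. Feedback then turns it into a ball map. All functions here are rational, without poles on the closed ball.

\subsection{Isometric Matrix Functions}
A finite dimensional space $\cW$ of $1\times r$ matrix functions is {\bf admissible} if it is spanned over $\CC$ by the rows of a matrix function $\Theta$ with $\Theta^*\Theta=I_r$ on the sphere. Multiplying $\Theta$ on the left by a constant unitary and deleting zero rows, we may take the rows to be a basis of $\cW$.

\begin{lemma}\label{lem:absorb}
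Let $\cW$ and $\Theta$ be as above, and let $T$ be a matrix function with $r$ columns. Suppose there are constant matrices $B$ and $C=C^*$ such that, on the sphere,
\[
 T^*T+T^*B\Theta+\Theta^*B^*T+\Theta^*C\Theta=0 .
\]
Then $\cW$ and the rows of $T$ together span an admissible space.
\end{lemma}

\begin{proof}
Put $T'=T+B\Theta$ and $C'=B^*B-C$. Then $T'^*T'=\Theta^*C'\Theta$ on the sphere. For small $\varepsilon>0$, stack $(I-\varepsilon C')^{1/2}\Theta$ on top of $\varepsilon^{1/2}T'$.
\end{proof}

Fix $k\ge1$ and write $z=(z_1,z')$. List the multi-indices $\beta$ in $n-1$ variables with $|\beta|\le k$ as $\beta_1,\dots,\beta_r$, in order of nondecreasing $|\beta|$. For a scalar function $h$, let
\[
 \nabla h=\big(\partial_{z_1}^{k-|\beta_i|}\partial_{z'}^{\beta_i}h\big)_{i=1}^r
\]
be the row of its derivatives of order $k$. Put $s=4k+2$.

\begin{lemma}\label{lem:space}
There is an admissible space of dimension at most $4n\binom{2k+n}n$ which contains $\nabla\big(z'^\beta/(z_1-b)\big)$ for all $|\beta|\le2k+1$ and $b=2,\dots,s+1$.
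\end{lemma}

\begin{proof}
Let $\cH_e$ be the space of homogeneous polynomials of degree $e$. The space $\nabla\cH_k$ consists of all constant rows, so it is admissible. Suppose an admissible $\cW$ contains $\nabla\cH_e$, where $e\ge k$. Since $\sum_l|z_l|^2=1$ on the sphere, Lemma \ref{lem:absorb} shows that $\cW+\sum_lz_l\nabla\cH_e$ is admissible. This space contains $\nabla\cH_{e+1}$, because Euler's identity gives
\[
 (e+1-k)\nabla h=\sum_lz_l\nabla(\partial_lh)\qquad\text{for } h\in\cH_{e+1}.
\]
After $k$ steps we have an admissible space of dimension at most $(n+1)\binom{2k+n}n$ containing $\nabla h$ for every polynomial $h$ of degree at most $2k$.

For $b\ge2$ consider
\[
 \Psi_b(z)=(\|z\|^2-1)^{2k+1}/|z_1-b|^2 .
\]
Dividing with remainder by $z_1-b$ and by $\bar z_1-b$ expresses $\Psi_b$ as a Hermitian form in the monomials of degree at most $2k$ and the functions $z'^\beta/(z_1-b)$ with $|\beta|\le2k+1$. The block belonging to the latter functions is the coefficient matrix of $(b^2-1+\|z'\|^2)^{2k+1}$, which is diagonal and positive definite. Hence
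\[
 \Psi_b=\tau^*\tau+\tau^*B\theta+\theta^*B^*\tau+\theta^*C\theta,
\]
where $\theta$ is the column of those monomials and $\tau$ is a column of positive multiples of the $z'^\beta/(z_1-b)$. All derivatives of $\Psi_b$ of order $2k$ vanish on the sphere. Differentiating $k$ times in $z$ and $k$ times in $\bar z$ therefore gives the hypothesis of Lemma \ref{lem:absorb} for $T=\nabla\tau$.

Apply that lemma for $b=2,\dots,s+1$ in turn. The dimension grows by at most $s\binom{2k+n}{n-1}=2n\binom{2k+n}n$.
\end{proof}

\subsection{Feedback}

\begin{proof}[Proof of Theorem {\rm\ref{thm:example}}]
Let the rows of $\Theta$ be a basis of the space in Lemma \ref{lem:space}, with $\Theta^*\Theta=I$ on the sphere. There are constant rows $c_1,\dots,c_r$ such that
\[
 c_i\Theta=\nabla\Big(z'^{\beta_i}\sum_{b=2}^{s+1}\frac1{z_1-b}\Big).
\]
The entries of this row after the $i$-th are zero. So for $\varepsilon>0$ the recursion
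\[
 u_1=1,\qquad u_{i+1}=\varepsilon\,c_i\Theta u\quad(1\le i<r)
\]
defines a column $u$ of rational functions without poles on the closed ball. Choose $\varepsilon$ so small that $S=I-\varepsilon^2\sum_{i<r}c_i^*c_i$ is positive definite, and let $f=S^{1/2}\Theta u$. On the sphere,
\[
 \|f\|^2=\|u\|^2-\sum_{i<r}|u_{i+1}|^2=1 .
\]

On the axis $z'=0$, only the $i$-th entry of $c_i\Theta$ is nonzero, and it has a pole of order $k-|\beta_i|+1$ at each $b$. On this axis $c_r\Theta u$ is $\varepsilon^{r-1}$ times the product of these $r$ entries. So it has $s$ poles, each of order
\[
 \sum_{|\beta|\le k}(k-|\beta|+1)=\binom{k+n}n .
\]
The function $c_r\Theta u$ is a linear combination of the entries of $f$. Thus $f$ is nonconstant, and it is a ball map by the maximum principle. Its reduced denominator does not vanish at $0$, and so has degree at least $s\binom{k+n}n$.

Finally, $f$ has at most $N=2s\binom{2k+n}{n-1}$ entries, and
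\[
 \binom{k+n}n\Big/\binom{2k+n}{n-1}=\frac{k+1}n\prod_{i=2}^n\frac{k+i}{2k+i}\ge\frac{k+1}{n\,2^{n-1}}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary {\rm\ref{cor:threshold}}]
Take $k=2^{n+1}$ in Theorem \ref{thm:example}. Then $D(n,N)>2N/n>(N-1)/(n-1)$, and
\[
 N\le\frac{4n\,(5\cdot2^n)^n}{n!}\le4n\Big(\frac{5e\,2^n}n\Big)^n\le\Big(\frac{32\cdot2^n}n\Big)^n .
\]
This is the upper bound for $N_*(n)$.

For $n\le6$ the lower bound holds because $(2^{n-3}/n)^n<n$. For $n\ge7$ it follows from Theorem \ref{thm:main}. Indeed, for $n=7$ the upper limit in \eqref{eq:range} exceeds $1200>(16/7)^7$. For $n\ge8$ we have $2^{n-2}\ge n(n-1)$, so that limit is at least $\frac12(2^{n-2}/n)^{n-1}\ge(2^{n-3}/n)^n$.

The bound $D(n,N)\le N^{1+1/(n-1)}$ follows from Theorem \ref{thm:general}. The lower bound for $D(n,N)$ follows from Theorem \ref{thm:example}, since $D(n,N)$ is positive and nondecreasing in $N$, and $4n\binom{2k+n}n$ is a polynomial of degree $n$ in $k$.
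\end{proof}

\end{document}
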